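\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{algorithm}{Algorithm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\Rev}{\mathrm{Rev}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\idle}{\mathrm{idle}}
\newcommand{\one}{\mathbf{1}}

\title{Truthfulness in Auctions: Give Up an Epsilon, Get a Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In combinatorial auctions with $m$ items and submodular or fractionally subadditive (XOS) bidders, demand queries suffice to approximate the optimal welfare within a constant factor, but the best published truthful mechanism loses a factor $O(\log\log m)$. Daskalakis and Syrgkanis recovered a constant by repeating the auction and letting the bidders learn. We show that the dependence on $m$ disappears in a single execution, with no learning and no prior, once an arbitrarily small constant incentive to lie is tolerated.

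For every $\eps>0$ we give a sequential auction for XOS bidders whose approximation ratio is $O(\log\log(1/\eps))$, independently of the numbers of items and bidders. For every outcome of its coins, the gains that the bidders can obtain from unilateral deviations \emph{add up} to at most an $\eps$ fraction of the welfare. Each bidder answers at most one demand query and one XOS query. A variant has the same ratio at all no-regret outcomes and at all Bayes--Nash equilibria, even with correlated valuations.

We also treat the standard per-bidder relaxation, in which the truth must earn each bidder a $1-\eps$ fraction of her best expected utility. Here we obtain ratio $O(1/\eps)$ in polynomial time with demand queries, and $O(\log(1/\eps)/\log\log(1/\eps))$ with polynomial communication. With value queries alone, approximate truthfulness is known to cost a polynomial factor.
\end{abstract}

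\section{Introduction}

How much welfare must a computationally bounded seller give up because her bidders are strategic? Algorithmic mechanism design has pursued this question above all in combinatorial auctions. There are $m$ items and $n$ bidders, and bidder $i$ has a private value $v_i(S)$ for each bundle $S$. The seller wants disjoint bundles $S_1,\dots,S_n$ whose welfare $\sum_i v_i(S_i)$ is close to the optimum, $\opt$.

The VCG mechanism is truthful and optimal, but it needs an exact optimum, which is out of reach for most classes of valuations. Without incentives the problem is well understood for XOS valuations, which include the submodular ones: polynomially many demand queries give an $e/(e-1)$-approximation~\cite{Fei09}. For truthful mechanisms, twenty years of work have lowered the ratio from $O(\log^2 m)$~\cite{DNS06} through $O(\log m)$~\cite{KV12}, $O(\sqrt{\log m})$~\cite{Dob16}, $O((\log\log m)^3)$~\cite{AS19} and $O((\log\log m)^2)$~\cite{AKS21} to the recent $O(\log\log m)$ of Rubinstein and Singla~\cite{RS26}. Each of these bounds grows with the market.

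Daskalakis and Syrgkanis~\cite{DS16} reached a constant by changing the solution concept. They showed that no-regret learning in simultaneous second price auctions is intractable, whereas a weaker guarantee, \emph{no-envy}, can be attained with demand and XOS queries and still yields half of the optimal welfare. This needs the same bidders to meet, with the same valuations, for a number of rounds polynomial in the size of the market. They left open whether demand queries give a constant factor to a truthful mechanism.

We answer that question up to an arbitrarily small error in the incentives. Fix the valuations and the mechanism's coins, and call a bidder's \emph{gain} the most that she can add to her utility by deviating alone. A mechanism is \emph{$\eps$-truthful in total} if the sum of all $n$ gains is always at most $\eps$ times the realized welfare. For $\eps=0$ this is universal truthfulness.

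\begin{theorem}\label{thm:main}
For every $\eps\in(0,1/2]$ there is a polynomial-time randomized auction for XOS bidders that is $\eps$-truthful in total and has expected welfare at least
\[
\frac{\opt}{O(\log\log(2/\eps))}.
\]
The hidden constant is absolute. Each bidder answers at most one demand query and one XOS query. Payments are nonnegative, and a bidder who follows the protocol never has negative utility. For submodular bidders, polynomially many demand queries suffice.
\end{theorem}

So a tolerance of $10^{-100}$ gives a constant ratio, and squaring the tolerance adds only $O(1)$ to our bound. At $\eps=1/\mathrm{poly}(m)$ the bound meets the $O(\log\log m)$ of~\cite{RS26}. The oracles are those used in~\cite{DS16}.

The truthful mechanisms of~\cite{AS19,AKS21,RS26} search for a good price for each item. They first confine that price to a window whose endpoints differ by a factor $\mathrm{poly}(m)$, and this is where $m$ enters their ratio. We replace that window by one of width $\mathrm{poly}(1/\eps)$, placed separately for each item. The proof has three steps.
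\begin{enumerate}
\item We run a posted-price auction in which a later bidder may take an item from an earlier one, but only at a price that has risen by $1/\eps$ times the earlier bidder's surplus on it. All the surplus destroyed in this way is an $\eps$ fraction of the prices finally paid. This bounds the bidders' total envy, and hence their total gain (Section~\ref{sec:buyback}).
\item That auction may lose a factor $1/\eps$, because a low bidder can lift a price above the value of the item's rightful owner. In that event, however, the price reveals the owner's value up to a factor $\mathrm{poly}(1/\eps)$. We search this window with $O(\log\log(1/\eps))$ truthful fixed-price auctions (Section~\ref{sec:search}).
\item We show that, for every bidder, each item of her optimal bundle is accounted for by one of these two steps. The windows depend on the bidders' own actions, so we classify her items in the run from which she is absent (Section~\ref{sec:welfare}).
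\end{enumerate}

\subsection{Small Incentives: Equilibria and Individual Guarantees}

Theorem~\ref{thm:main} invites two questions. What happens if the bidders do pursue their small gains? And can each bidder's gain be made small relative to her own utility?

\subsubsection{Welfare under Strategic Play}

Our welfare analysis applies to arbitrary behavior, with a loss equal to the bidders' total envy. If displaced bidders are compensated, then following the protocol keeps a bidder's envy small against any opponents. This gives an equilibrium guarantee, at the cost of bounding the gains one at a time.

\begin{theorem}\label{thm:insured}
The auction of Theorem~\ref{thm:main} has a variant, with nonnegative revenue, in which no bidder's gain exceeds $2\eps\cdot\opt$ and the following holds. Suppose that it is executed $T$ times, and that each bidder's expected average regret against the single strategy of following the protocol is at most $r$. Then the expected average welfare is at least
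\[
\frac{\opt}{O(\log\log(2/\eps))}-nr.
\]
The same bound, with $r=0$ and $\E[\opt]$ in place of $\opt$, holds at every Bayes--Nash equilibrium under any joint distribution of XOS valuations.
\end{theorem}

\subsubsection{A Guarantee for Every Bidder}

In Theorem~\ref{thm:main}, a bidder with a negligible share of the welfare may gain much relative to her own utility. The standard relaxation that excludes this is \emph{$(1-\eps)$-truthfulness in expectation}~\cite{DRVY11}: whatever the others report, the truth earns each bidder at least a $1-\eps$ fraction of the expected utility of any lie. A different mechanism achieves a constant ratio in this sense too.

\begin{theorem}\label{thm:tie}
For every $\eps\in(0,1/2]$ there are $(1-\eps)$-truthful-in-expectation mechanisms for XOS bidders with
\begin{enumerate}
\item[(a)] ratio $1/(\eps(1-\eps))$, using polynomial time and demand queries only;
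\item[(b)] ratio $k/(1-\eps)$, where $k$ is the least integer with $k!\ge1/\eps$, using polynomial communication. As $\eps\to0$ this is $O(\log(1/\eps)/\log\log(1/\eps))$.
\end{enumerate}
Payments are nonnegative, and truthful bidders have nonnegative expected utility.
\end{theorem}

Dughmi and Vondr\'ak~\cite{DV15} proved that, with value queries, even approximately truthful-in-expectation mechanisms for submodular bidders lose a factor $m^{\Omega(1)}$. Part (a) shows that demand queries reduce this loss to a constant.

\section{Preliminaries}

For $p\in\R^m$ we write $p(S)=\sum_{j\in S}p_j$. Logarithms are in base two. A bidder's utility $u_i$ is her value minus her payment. Thus the welfare $\SW$ equals $\sum_iu_i$ plus the seller's revenue.

A valuation $v$ is \emph{XOS} if every bundle $S$ has a \emph{supporting clause}: a vector $a\in\R_+^m$ with $a(S)=v(S)$ and $a(Z)\le v(Z)$ for all $Z\subseteq[m]$. An \emph{XOS query} returns such a clause for a given $S$. A \emph{demand query} returns a bundle maximizing $v(S)-p(S)$ at given prices $p$; an item is made unavailable by a prohibitive price. All input numbers are rationals of polynomial length. Value queries can be simulated by polynomially many demand queries~\cite{BN09}. For a submodular valuation, the marginal values of the items of $S$, added in any order, form a supporting clause, so XOS queries can be simulated as well.

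Throughout we fix an optimal allocation $O_1,\dots,O_n$. For $j\in O_i$ we let $w_j$ be the weight of $j$ in a fixed supporting clause of $v_i$ for $O_i$. Then
\begin{equation}\label{eq:w}
v_i(Z)\ge w(Z)\quad\text{for all }Z\subseteq O_i,\qquad \sum_iw(O_i)=\opt.
\end{equation}

\paragraph{Approximate truthfulness.} Each of our mechanisms prescribes a \emph{sincere} strategy, which depends only on the bidder's own valuation. It can be played on her behalf by querying that valuation.

\begin{defn}[Truthfulness in total]
Fix the valuations and the mechanism's coins, and let $u_i$ and $\SW$ refer to sincere play. The gain $\gamma_i$ is the supremum of bidder $i$'s utility over all her strategies, the others being sincere, minus $u_i$. The mechanism is $\eps$-truthful in total if $\sum_i\gamma_i\le\eps\cdot\SW$ for all valuations and all coins.
\end{defn}

\begin{defn}[Truthfulness in expectation~\cite{DRVY11}]
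A direct mechanism is $(1-\eps)$-truthful in expectation if, for every bidder $i$, true valuation $v_i$, alternative report $v_i'$ and reports $v_{-i}$,
\[
\E[u_i(v_i,v_{-i})]\ge(1-\eps)\,\E[u_i(v_i',v_{-i})].
\]
\end{defn}

\section{Posted Prices with Buyback}\label{sec:buyback}

Our first auction lets a bidder protect her items by raising their prices. She pays a small fee for the protection, so declaring an item priceless is not free.

\begin{algorithm}[Buyback auction]\label{alg:buyback}
All prices start at zero. The participants move once each, in order of index.
\begin{enumerate}
\item Bidder $i$ sees the current prices $p^i$. She claims any bundle $S_i$ and names a stake $s_{ij}\ge0$ for each $j\in S_i$.
\item She becomes the holder of each $j\in S_i$, displacing its previous holder. The price of $j$ rises by $s_{ij}/\eps$.
\end{enumerate}
At the end, each claimed item $j$ goes to its last holder $h$, who pays $p^h_j+\eps s_{hj}$. Nobody else pays for $j$.
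\end{algorithm}

Let $P$ be the final price vector, and let $X_i\subseteq S_i$ be the bundle that $i$ keeps. Let $\rev_j$ be the payment for item $j$, which is zero if $j$ is never claimed. The \emph{demand utility} of bidder $i$ is
\[
D_i=\max_S\ \big(v_i(S)-p^i(S)\big).
\]
It is determined before she moves. It is also the Walrasian benchmark that underlies no-envy learning~\cite{DS16}, so we call $D_i-u_i$ her \emph{envy}.

\begin{lemma}[Arbitrary play]\label{lem:any}
However the bidders play, prices never decrease, and:
\begin{enumerate}
\item[(a)] if $h$ is the last holder of $j$, the stakes on $j$ of the displaced bidders sum to $\eps p^h_j$;
\item[(b)] $\rev_j\ge\eps^2P_j$ for every item $j$;
\item[(c)] $u_i\le D_i$ for every participant $i$.
\end{enumerate}
\end{lemma}

A sincere bidder claims a bundle $S_i$ attaining $D_i$. She takes a supporting clause $a^i$ for $S_i$ and stakes her surplus on each item, $s_{ij}=a^i_j-p^i_j$.

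\begin{lemma}[Sincere play]\label{lem:sincere}
Whatever the others do, the stakes of a sincere bidder $i$ are nonnegative and sum to $D_i$, and $u_i\ge(1-\eps)\sum_{j\in X_i}s_{ij}$. If all participants are sincere, then
\[
\sum_i(D_i-u_i)\le\eps\sum_iv_i(X_i).
\]
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:buyback}.

\paragraph{A first consequence: a deterministic constant.} Run Algorithm~\ref{alg:buyback} on all bidders. By the two lemmas it is $\eps$-truthful in total. Under sincere play, \eqref{eq:w} gives $D_i\ge w(O_i)-P(O_i)$. Also $P_j\le a^h_j/\eps$ for the last holder $h$ of $j$, so $P([m])\le\SW/\eps$. Therefore
\[
\opt\le\sum_iD_i+P([m])\le(1+\eps+1/\eps)\,\SW.
\]
For comparison, the best published deterministic truthful mechanism has ratio $O(\sqrt{m/\log m})$~\cite{QW24}. The factor $1/\eps$ is really lost here: on a single item, a bidder of value $1$ blocks any later bidder of value below $1/\eps$.

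\section{Searching for Prices in a Window}\label{sec:search}

In a \emph{fixed-price auction} every item has a posted price, and the participants take turns buying any bundle of unsold items. Here $D_i$ is the maximum of $v_i(S)-p(S)$ over the bundles available at $i$'s turn. Again $u_i\le D_i$. A sincere bidder buys a maximizer, so her envy is zero.

We choose the prices of a sequence of such auctions by the weighted-median rule for binary search with errors (see~\cite{RMKWS80,EKS16}). Set
\[
K=\lceil2\log(1/\eps)\rceil+2,\qquad L=\lceil5\log K\rceil.
\]
Then $K\ge4$, $L\ge10$ and $L=O(\log\log(2/\eps))$.

\begin{algorithm}[Price search for item $j$]\label{alg:search}
Given $P_j$, rung $k\in\{0,\dots,K-1\}$ has price $2^{-k}P_j$ and initial weight $1$. In each of $L$ stages:
\begin{enumerate}
\item Let $\ell$ be the least index such that rungs $0,\dots,\ell$ carry at least half of the total weight. Post the price of rung $\ell$.
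\item If the item sells, halve the weights of all rungs $k\ge\ell$. Otherwise halve the weights of all rungs $k\le\ell$.
\end{enumerate}
\end{algorithm}

Whether an item sells depends on the other prices and on who takes part, so the search need not converge. We need less than convergence. Call a stage \emph{useful for the value $z$} if the item either sells at a price of at least $z/4$, or remains unsold at a price of at most $z/2$. The first outcome yields revenue. The second offers utility to a bidder who values the item at $z$.

\begin{lemma}[Search]\label{lem:search}
For every sequence of sale outcomes and every $z$ with $\eps^2P_j<z<2P_j$, at least $L/5$ stages are useful for $z$.
\end{lemma}

The proof is in Appendix~\ref{app:search}. We can now state the auction of Theorem~\ref{thm:main}.

\begin{algorithm}[The full auction]\label{alg:full}
\leavevmode
\begin{enumerate}
\item Give the bidders independent labels $g_i$. The label is $\idle$ with probability $1/4$, is $0$ with probability $1/4$, and is each of $1,\dots,L$ with probability $1/(2L)$.
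\item In stage $0$, run the buyback auction on the bidders with label $0$. Let $P$ be its final prices.
\item In stage $t=1,\dots,L$, run a fixed-price auction on the bidders with label $t$, in order of index. All items are available at the start of the stage. Each item $j$ is priced by its own copy of Algorithm~\ref{alg:search}.
\item Draw $\tau$ uniformly from $\{0,\dots,L\}$. Carry out the allocation and payments of stage $\tau$ only.
\end{enumerate}
\end{algorithm}

At her turn, a bidder sees the current stage and all moves made so far. A strategy maps this information to a move. The labels of bidders who have not moved are not announced.

\section{From Small Envy to High Welfare}\label{sec:welfare}

Let $B_i=D_i$ if $g_i=\tau$, and $B_i=0$ otherwise. Given the coins and the others' strategies, $B_i$ does not depend on $i$'s strategy. Her envy in the full auction is $B_i-u_i$. Let $\Rev$ be the sum of the payments made for items in stage $\tau$.

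\begin{theorem}\label{thm:key}
For XOS valuations and any profile of strategies in Algorithm~\ref{alg:full},
\[
\E\Big[\sum_iB_i+\Rev\Big]\ge\frac{\opt}{20(L+1)}.
\]
\end{theorem}

\begin{proof}[Proof sketch]
Fix a bidder $i$ and an item $j\in O_i$, and let $\bar P_j$ be the final buyback price of $j$ in the run where $i$ is idle. If $w_j\ge2\bar P_j$, then $j$ is cheap for $i$ whenever she joins stage $0$. If $w_j\le\eps^2\bar P_j$, then $j$ earns revenue at least $w_j$ in stage $0$ whenever she is idle. Otherwise $w_j$ lies in the search window, and $L/5$ stages are useful for it. Each of them yields revenue when she is idle, or demand utility when she joins it. Appendix~\ref{app:welfare} gives the full proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix the labels and $\tau$. A bidder with $g_i\ne\tau$ has utility zero whatever she does. A bidder with $g_i=\tau$ has utility at most $D_i$ whatever she does. Hence $\gamma_i\le B_i-u_i$, with the right side evaluated at sincere play. If $\tau\ge1$ these envies are all zero, and if $\tau=0$ Lemma~\ref{lem:sincere} bounds their sum. In both cases
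\[
\sum_i\gamma_i\le\sum_i(B_i-u_i)\le\eps\cdot\SW.
\]
Since $\SW=\sum_iu_i+\Rev$, we also get $(1+\eps)\SW\ge\sum_iB_i+\Rev$. Theorem~\ref{thm:key} now gives
\[
\E[\SW]\ge\frac{\opt}{30(L+1)}.
\]
Payments are nonnegative by definition. Sincere utilities are nonnegative by Lemma~\ref{lem:sincere} and because $D_i\ge0$. Each bidder moves at most once, and a sincere move takes one demand query and at most one XOS query. The remaining work is polynomial in the input length and $\log(1/\eps)$.
\end{proof}

\paragraph{Insuring the displaced.} The auction of Theorem~\ref{thm:insured} adds one rule. If $\tau=0$, every bidder $i$ who was displaced from an item $j$ is paid her stake $s_{ij}$. By Lemma~\ref{lem:any}(a), this costs at most an $\eps$ fraction of the revenue. A sincere bidder now has utility at least $(1-\eps)B_i$ against any opponents, and so does, on average, anyone who does not regret deviating from sincere play. Theorem~\ref{thm:insured} then follows from Theorem~\ref{thm:key}; see Appendix~\ref{app:welfare}.

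\section{Individual Guarantees via Fractional VCG}\label{sec:tie}

VCG is truthful over fractional allocations, and the difficulty lies in rounding them. Lavi and Swamy~\cite{LS11} round so that the probability of every \emph{bundle} is scaled by exactly the same factor, which costs a factor of order $\sqrt m$. We only scale the probability of every \emph{item} by exactly the same factor $c$. An XOS bidder who tells the truth then keeps a $c$ fraction of her fractional VCG utility. A liar may keep more than a $c$ fraction of her value. But the fractional VCG price is convex in the item probabilities, so she pays at least the full price of the lottery that she actually receives.

To bring $c$ close to $1$ we either sell a small fraction $q$ of each item, or let up to $k$ bidders share it at random. Sharing uses the proxy valuations of Dobzinski, Fu and Kleinberg~\cite{DFK10},
\[
v^{(k)}(S)=\E[v(S\cap A)],
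\]
where $A$ contains each item independently with probability $1/k$. Note that $v^{(1)}=v$.

For a set $N$ of bidders and capacities $z\in\R_+^m$, let $\mathrm{LP}(N,z)$ be the following linear program in the reported valuations, and also its value:
\[
\max\ \sum_{i\in N}\E_{R\sim y_i}\big[v_i^{(k)}(R)\big]
\qquad\text{subject to}\qquad
\sum_{i\in N}\Pr_{R\sim y_i}[j\in R]\le z_j\quad\text{for all }j.
\]
Here each $y_i$ ranges over distributions on bundles. The fractional VCG price to bidder $i$ of item probabilities $x\in[0,q]^m$ is
\[
C_i(x)=\mathrm{LP}([n]\setminus\{i\},\,q\one)-\mathrm{LP}([n]\setminus\{i\},\,q\one-x).
\]

\begin{algorithm}[Fractional VCG with exact item probabilities]\label{alg:vcg}
The parameters are $q\in(0,1]$ and an integer $k\ge1$ such that $c=1-q^k/k!$ is positive.
\begin{enumerate}
\item Find an optimal solution $y$ of $\mathrm{LP}([n],q\one)$. Draw requests $R_i\sim y_i$ independently. Let $x_{ij}=\Pr[j\in R_i]$, and let $\pi_{ij}$ be the probability that fewer than $k$ bidders other than $i$ request $j$.
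\item If $j\in R_i$ and fewer than $k$ other bidders request $j$, accept this request with probability $c/\pi_{ij}$. Reject all other requests.
\item Independently for each item, give it to at most one bidder, so that each bidder whose request for it was accepted receives it with probability $1/k$.
\item Charge bidder $i$ the amount $c\cdot C_i(x_i)$.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:vcg}
Algorithm~\ref{alg:vcg} is well defined and its payments are nonnegative. For an XOS bidder, the truth yields nonnegative expected utility, and at least $c$ times the expected utility of any report. If all bidders are XOS and truthful, the expected welfare is at least $(cq/k)\cdot\opt$.
\end{lemma}

Theorem~\ref{thm:tie}(a) is the case $k=1$, $q=\eps$, and Theorem~\ref{thm:tie}(b) is the case $q=1$. The proofs are in Appendix~\ref{app:tie}.

\paragraph{Beyond XOS and positive $\eps$.} Our results do not decide the case $\eps=0$, and we prove no lower bound on the dependence on $\eps$. In particular, we do not know whether the ratio of Theorem~\ref{thm:main} is compatible with the individual guarantee of Theorem~\ref{thm:tie}. Both proofs use a supporting clause to bound the harm of losing part of a bundle, so neither covers general subadditive valuations.

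\section{Further Related Work}

Closest to Theorem~\ref{thm:main} are the price-learning mechanisms of~\cite{AS19,AKS21,RS26}. From them we take the scheme of running trial fixed-price auctions on random groups and carrying out one of them. Rubinstein and Singla~\cite{RS26} already lose only a factor logarithmic in the number of candidate prices, by means of a calibration algorithm. Our search rule is an elementary substitute for theirs. What is new is that the number of candidates need not depend on $m$. The accounting by revenue and utility is standard for posted prices~\cite{FGL15}.

With $\eps=1$, the allocation rule of the buyback auction under sincere play is the greedy algorithm of Dobzinski, Nisan and Schapira~\cite{DNS10}. D\"utting et al.~\cite{DKLRS24} use greedy prices computed on a sample in a non-truthful prophet inequality. Requiring a markup before a sale is cancelled comes from the buyback problem~\cite{BHK09,CFMP09}, and Constantin et al.~\cite{CFMP09} also compensate displaced bidders. The fee on stakes resembles a self-assessed property tax~\cite{PW17}.

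Algorithm~\ref{alg:vcg} builds on~\cite{LS11,DFK10}, and on the idea of equalizing success probabilities by extra rejections~\cite{APTT03}. The mechanism of~\cite{DFK10} equalizes whole bundles. It is exactly truthful in expectation and has ratio $O(\log m/\log\log m)$. Like our Theorem~\ref{thm:tie}(b), it asks demand queries about proxy valuations, so it is efficient in communication only. Dughmi et al.~\cite{DRVY11} obtain a constant ratio with $(1-\eps)$-truthfulness in expectation for weighted matroid rank sums, a subclass of submodular valuations.

Constant ratios at equilibrium are known for simple auctions~\cite{ST13} and for pay-your-bid rounding mechanisms~\cite{DKT15}, and the proof of Theorem~\ref{thm:insured} follows the pattern of those smoothness arguments. Those results do not provide a strategy that is nearly a best response whatever the others' valuations are.

\appendix

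\section{Omitted Proofs from Section~\ref{sec:buyback}}\label{app:buyback}

\begin{proof}[Proof of Lemma~\ref{lem:any}]
Stakes are nonnegative, so prices never decrease.

(a) The price of $j$ starts at zero and rises by $s_{ij}/\eps$ with each claim. The bidders who claim $j$ before its last holder $h$ are exactly those displaced from it. Hence $p^h_j$ is $1/\eps$ times the sum of their stakes.

(b) If $j$ is never claimed, then $P_j=0$. Otherwise
\[
\eps^2P_j=\eps^2p^h_j+\eps s_{hj}\le p^h_j+\eps s_{hj}=\rev_j.
\]

(c) Bidder $i$ pays at least $p^i(X_i)$, so $u_i\le v_i(X_i)-p^i(X_i)\le D_i$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sincere}]
Let $j\in S_i$. Since $S_i$ is demanded, dropping $j$ does not raise the utility. Hence
\[
p^i_j\le v_i(S_i)-v_i(S_i\setminus\{j\})\le a^i(S_i)-a^i(S_i\setminus\{j\})=a^i_j,
\]
so $s_{ij}\ge0$. The stakes sum to $a^i(S_i)-p^i(S_i)=D_i$. Since $v_i(X_i)\ge a^i(X_i)$,
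\[
u_i\ge\sum_{j\in X_i}\big(a^i_j-p^i_j-\eps s_{ij}\big)=(1-\eps)\sum_{j\in X_i}s_{ij}.
\]
Subtracting from $D_i$ gives
\[
D_i-u_i\le\eps\sum_{j\in X_i}s_{ij}+\sum_{j\in S_i\setminus X_i}s_{ij}.
\]
Now let all participants be sincere, and sum over $i$. Grouped by item, the last terms add up to $\eps\sum_hp^h(X_h)$, by Lemma~\ref{lem:any}(a). Therefore
\[
\sum_i(D_i-u_i)\le\eps\sum_i\sum_{j\in X_i}(s_{ij}+p^i_j)=\eps\sum_ia^i(X_i)\le\eps\sum_iv_i(X_i).\qedhere
\]
\end{proof}

\section{Omitted Proofs from Section~\ref{sec:search}}\label{app:search}

\begin{proof}[Proof of Lemma~\ref{lem:search}]
Rung $0$ has price $P_j>z/2$. Rung $K-1$ has price at most $\eps^2P_j/2<z/2$. Let $k^*$ be the first rung whose price is at most $z/2$. Then $k^*\ge1$, and its price exceeds $z/4$.

A stage in which the weight of $k^*$ is halved is useful for $z$. Indeed, if the item sold, then $k^*\ge\ell$, so the posted price exceeded $z/4$. If it did not sell, then $k^*\le\ell$, so the posted price was at most $z/2$.

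By the choice of $\ell$, each of the sets $\{k\le\ell\}$ and $\{k\ge\ell\}$ carries at least half of the total weight. So every stage multiplies the total weight by at most $3/4$. If the weight of $k^*$ is halved $H$ times, then $2^{-H}\le K(3/4)^L$. Using $\log(4/3)>2/5$ and $\log K\le L/5$, we get
\[
H\ge L\log(4/3)-\log K\ge L/5.\qedhere
\]
\end{proof}

\section{Omitted Proofs from Section~\ref{sec:welfare}}\label{app:welfare}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
The bidders' randomness is independent of the auction's coins, so we condition on it and assume that the strategies are deterministic. The run of all $L+1$ stages is then a function of the labels.

Let $\rev^t_j$ be the payment for item $j$ recorded in stage $t$. Give bidder $i$ the credit
\[
\Gamma_i=\begin{cases}
D_i&\text{if }g_i\ne\idle,\\[2pt]
\sum_{t=0}^L\sum_{j\in O_i}\rev^t_j&\text{if }g_i=\idle.
\end{cases}
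\]
The bundles $O_i$ are disjoint and payments are nonnegative. Also $\tau$ is uniform and independent of the run. Hence
\[
(L+1)\,\E\Big[\sum_iB_i+\Rev\Big]
=\E\Big[\sum_{i:\,g_i\ne\idle}D_i+\sum_{t=0}^L\sum_{j}\rev^t_j\Big]
\ge\sum_i\E[\Gamma_i].
\]
By \eqref{eq:w}, it suffices to prove that $\E[\Gamma_i\mid g_{-i}]\ge w(O_i)/20$ for every bidder $i$ and all labels $g_{-i}$ of the others.

\medskip\noindent\textbf{The reference run.}
Fix $i$ and $g_{-i}$. The \emph{reference run} is the run with $g_i=\idle$. It is determined by $g_{-i}$. Suppose instead that $g_i=t$. The bidders who move before $i$ see exactly what they see in the reference run, so they make the same moves. Thus $i$ faces the prices and available items found at the corresponding point of stage $t$ of the reference run.

Let $\bar P$ be the final prices of stage $0$ in the reference run. Partition $O_i$ into
\[
H=\{j\in O_i:w_j\ge2\bar P_j\},\qquad
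F=\{j\in O_i\setminus H:w_j\le\eps^2\bar P_j\},\qquad
M=O_i\setminus(H\cup F).
\]
For $1\le t\le L$, consider stage $t$ of the reference run. Let $Y_t$ consist of the items $j\in M$ that sell at a price of at least $w_j/4$. Let $Z_t$ consist of those that remain unsold at a price of at most $w_j/2$. Every $j\in M$ satisfies $\eps^2\bar P_j<w_j<2\bar P_j$. So Lemma~\ref{lem:search}, applied to each such item with $z=w_j$, gives
\begin{equation}\label{eq:useful}
\sum_{t=1}^L\big(w(Y_t)+w(Z_t)\big)\ge\frac L5\,w(M).
\end{equation}

\noindent\textbf{The credit for each label.}
\begin{itemize}
\item If $g_i=0$, the prices that $i$ faces are at most $\bar P$, since prices never decrease. By \eqref{eq:w},
\[
\Gamma_i\ge v_i(H)-\bar P(H)\ge w(H)/2.
\]
\item If $g_i=t\ge1$, all of $Z_t$ is available at her turn, at a total price of at most $w(Z_t)/2$. By \eqref{eq:w}, $\Gamma_i\ge w(Z_t)/2$.
\item If $g_i=\idle$, the actual run is the reference run. Lemma~\ref{lem:any}(b) gives $\rev^0_j\ge\eps^2\bar P_j\ge w_j$ for $j\in F$. Hence $\Gamma_i\ge w(F)+\frac14\sum_{t=1}^Lw(Y_t)$.
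\end{itemize}

\noindent\textbf{Averaging.}
The label $g_i$ is independent of $g_{-i}$. Therefore
\[
\E[\Gamma_i\mid g_{-i}]\ge\frac{w(H)}8+\frac{w(F)}4+\sum_{t=1}^L\Big(\frac{w(Y_t)}{16}+\frac{w(Z_t)}{4L}\Big).
\]
Since $L\ge4$, we have $1/16\ge1/(4L)$, and \eqref{eq:useful} bounds the last sum from below by $w(M)/20$. The right side is thus at least $w(O_i)/20$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:insured}]
Compensation changes neither the available moves nor the way prices evolve. So Theorem~\ref{thm:key} still holds, with $\Rev$ denoting the revenue before compensation. By Lemma~\ref{lem:any}(a), the compensation for an item $j$ with last holder $h$ is $\eps p^h_j\le\eps\cdot\rev_j$. The net revenue is therefore at least $(1-\eps)\Rev\ge0$, and
\begin{equation}\label{eq:net}
\SW\ge\sum_iu_i+(1-\eps)\Rev.
\end{equation}

Suppose that $i$ is sincere and $g_i=\tau=0$. By Lemma~\ref{lem:sincere}, her utility including compensation is at least
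\[
(1-\eps)\sum_{j\in X_i}s_{ij}+\sum_{j\in S_i\setminus X_i}s_{ij}\ge(1-\eps)D_i.
\]
In all other cases a sincere bidder has utility exactly $B_i$. So sincere play earns at least $(1-\eps)B_i$ against any opponents.

\medskip\noindent\textbf{Gains.}
A bidder can gain only if $g_i=\tau=0$. Let her play arbitrarily while the others are sincere. Her utility is at most $D_i$ plus her compensation. If she is displaced from $j$, its last holder $h$ is sincere, so $s_{ij}\le\eps p^h_j\le\eps a^h_j$. Her compensation is thus at most $\eps\sum_{h\ne i}v_h(X_h)\le\eps\cdot\opt$. Since $D_i\le\opt$, her gain is at most $\eps D_i+\eps\cdot\opt\le2\eps\cdot\opt$.

\medskip\noindent\textbf{Welfare.}
Each execution uses fresh coins, independent of the strategies chosen for it. So Theorem~\ref{thm:key} applies to each execution. Let $\E$ now include the average over the $T$ executions. Replacing $i$'s strategy by the sincere one does not change $B_i$, so the regret assumption gives $\E[u_i]\ge(1-\eps)\E[B_i]-r$. By \eqref{eq:net},
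\[
\E[\SW]\ge(1-\eps)\,\E\Big[\sum_iB_i+\Rev\Big]-nr\ge\frac{\opt}{40(L+1)}-nr.
\]

In a Bayes--Nash equilibrium the sincere strategy is an available deviation, because it depends only on the bidder's own valuation. Hence $\E[u_i]\ge(1-\eps)\E[B_i]$. Apply Theorem~\ref{thm:key} conditionally on the valuation profile and take expectations. The same calculation gives $\E[\SW]\ge\E[\opt]/(40(L+1))$.
\end{proof}

\section{Omitted Proofs from Section~\ref{sec:tie}}\label{app:tie}

\begin{proof}[Proof of Lemma~\ref{lem:vcg}]
We use two facts about an XOS valuation $v$.

First, let $Q$ be a random subset of a fixed bundle $R$ that contains each item of $R$ with probability $\theta$. A supporting clause $a$ for $R$ gives
\begin{equation}\label{eq:sample}
\E[v(Q)]\ge\E[a(Q)]=\theta\,v(R).
\end{equation}
In particular, $v^{(k)}(R)\ge v(R)/k$.

Second, $v^{(k)}$ is XOS. Given $S$, let $a^A$ be a supporting clause of $v$ for $S\cap A$, set to zero outside $S\cap A$. Then $b=\E_A[a^A]$ satisfies $b(S)=v^{(k)}(S)$. For every $Z$ it also satisfies $b(Z)=\E[a^A(Z\cap A)]\le v^{(k)}(Z)$.

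\medskip\noindent\textbf{The rounding.}
By a union bound, the probability that at least $k$ bidders other than $i$ request $j$ is at most
\[
\sum_{\substack{I\subseteq[n]\setminus\{i\}\\|I|=k}}\ \prod_{h\in I}x_{hj}\le\frac1{k!}\Big(\sum_hx_{hj}\Big)^k\le\frac{q^k}{k!}.
\]
So $\pi_{ij}\ge c$, and Step 2 is well defined. A request is accepted only if the item has at most $k$ requests in all, so Step 3 is well defined too.

Let $Q_i\subseteq R_i$ be the set of $i$'s accepted requests. The others' requests are independent of $R_i$, so
\begin{equation}\label{eq:exact}
\Pr[j\in Q_i\mid R_i]=c\qquad\text{for all }j\in R_i.
\end{equation}
Given all accepted requests, $i$ receives each item of $Q_i$ independently with probability $1/k$. Whatever she reports, her expected true value is therefore $\E[v_i^{(k)}(Q_i)]$.

\medskip\noindent\textbf{The benchmark.}
Fix the others' reports. The value $\mathrm{LP}([n]\setminus\{i\},z)$ is nondecreasing in $z$. It is also concave in $z$, because feasible solutions can be mixed. So $C_i$ is nonnegative and convex, and $C_i(0)=0$. With $v_i$ the true valuation, define
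\[
U_i=\sup_{\mu}\ \Big(\E_{R\sim\mu}\big[v_i^{(k)}(R)\big]-C_i(x(\mu))\Big).
\]
Here $\mu$ ranges over the distributions on bundles whose vector $x(\mu)$ of item probabilities lies in $[0,q]^m$. The number $U_i$ does not depend on $i$'s report, and the empty bundle shows that $U_i\ge0$.

\medskip\noindent\textbf{Any report earns at most $U_i$.}
By \eqref{eq:exact}, the distribution of $Q_i$ has item probabilities exactly $cx_i\in[0,q]^m$. Convexity gives $c\cdot C_i(x_i)\ge C_i(cx_i)$. So her expected utility satisfies
\[
\E\big[v_i^{(k)}(Q_i)\big]-c\cdot C_i(x_i)\le\E\big[v_i^{(k)}(Q_i)\big]-C_i(cx_i)\le U_i.
\]

\noindent\textbf{The truth earns at least $cU_i$.}
Suppose that $i$ reports $v_i$. Optimizing over the others' variables first shows that $y_i$ maximizes
\[
\E_{R\sim\mu}\big[v_i^{(k)}(R)\big]+\mathrm{LP}\big([n]\setminus\{i\},\,q\one-x(\mu)\big)
\]
over $\mu$. This differs by a constant from the expression defining $U_i$, so $y_i$ attains $U_i$. Apply \eqref{eq:sample} to $v_i^{(k)}$, conditionally on $R_i$, using \eqref{eq:exact}. Her expected utility is at least
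\[
c\,\E\big[v_i^{(k)}(R_i)\big]-c\cdot C_i(x_i)=cU_i\ge0.
\]

\noindent\textbf{Welfare.}
By the same use of \eqref{eq:sample}, the expected welfare under truthful reports is at least $c\cdot\mathrm{LP}([n],q\one)$. It is feasible to give each bidder $O_i$ with probability $q$ and the empty bundle otherwise. So $\mathrm{LP}([n],q\one)\ge q\sum_iv_i^{(k)}(O_i)\ge(q/k)\cdot\opt$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tie}]
For (a), take $k=1$ and $q=\eps$, so that $c=1-\eps$. For (b), take $q=1$ and the least $k$ with $k!\ge1/\eps$, so that $c\ge1-\eps$. Lemma~\ref{lem:vcg} gives the claimed incentive and welfare guarantees.

It remains to implement the mechanism. By optimality, $\mathrm{LP}([n]\setminus\{i\},q\one-x_i)$ equals the others' total value in the solution $y$. So we need only solve the $n+1$ programs $\mathrm{LP}(N,q\one)$ with $N=[n]$ or $N=[n]\setminus\{i\}$. The dual of such a program is
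\[
\min\ \sum_{i\in N}\lambda_i+q\sum_jp_j
\qquad\text{subject to}\qquad
p\ge0,\quad\lambda_i+p(S)\ge v_i^{(k)}(S)\ \text{ for all }i\in N,\ S\subseteq[m].
\]
One demand query and one value query to each $v_i^{(k)}$ separate its constraints. As for the usual configuration LP~\cite{BN09}, the ellipsoid method then finds an exactly optimal primal solution with polynomial support, in polynomial time. Each $\pi_{ij}$ is a tail probability of a sum of independent Bernoulli variables, and is computed by dynamic programming.

For $k=1$ the queries concern $v_i$ itself, which proves (a). For larger $k$ each bidder answers them for her own proxy valuation. The queries and answers have length polynomial in the input length and $\log k$, which proves (b).
\end{proof}

\end{document}
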